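\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpt}{{\bf K}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\qqq}{\mathfrak{q}}
\newcommand{\muPl}{\mu_{\mathrm{Pl}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
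\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Limit multiplicities and the congruence subgroup problem]{Effective limit multiplicities and the congruence subgroup problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the subgroups of finite index in a cocompact arithmetic lattice satisfy the limit multiplicity formula with a power saving if and only if the congruence kernel is finite. This uses the Margulis--Platonov conjecture, whose remaining cases were recently announced. For cocompact lattices in $\Sp(m,1)$, $m\ge3$, we show unconditionally that the congruence subgroup property is equivalent to a power saving for the fourth Betti numbers of the finite covers.
\end{abstract}
\maketitle

\tableofcontents

Let $H$ be a finite product of semisimple groups over local fields, and let $\Delta\subseteq H$ be a cocompact lattice. Every irreducible unitary representation $\pi$ of $H$ occurs in $L^2(\Delta\backslash H)$ with a finite multiplicity $m_\Delta(\pi)$. These numbers are recorded by the measure
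\[
 \mu_\Delta=\frac{1}{\vol(\Delta\backslash H)}\sum_{\pi}m_\Delta(\pi)\,\delta_\pi
\]
on the unitary dual. Fix a maximal compact subgroup $\cpt\subseteq H$, and write $\HHH(H)$ for the bi-$\cpt$-finite functions in $C_c^\infty(H)$. For such a function put $\widehat h(\pi)=\tr\pi(h)$, so that the Plancherel measure satisfies $\muPl(\widehat h)=h(1)$. The limit multiplicity problem asks whether $\mu_\Delta(\widehat h)$ tends to $\muPl(\widehat h)$ as the covolume of $\Delta$ grows. In its effective form it asks for an estimate
\begin{equation}\label{eq:power}
 \bigl|\mu_\Delta(\widehat h)-\muPl(\widehat h)\bigr|\ll_h\vol(\Delta\backslash H)^{-\delta}
\end{equation}
with some $\delta>0$.

The problem goes back to \cite{DW78}. For the congruence subgroups of a fixed cocompact arithmetic lattice, \eqref{eq:power} follows from \cite{ABB17}. For non-uniform lattices one counts the discrete spectrum, and congruence subgroups were treated in \cite{FLM15,FL18}. Matz \cite{Ma17} proved \eqref{eq:power} with any $\delta<1/3$ for the non-commensurable lattices $\SL_2(\OOO_F)$, where $F$ runs over the number fields of a given signature. Other non-commensurable families are studied in \cite{Fr21,FHR26}. All of these arguments rest on the arithmetic of congruence lattices.

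In higher rank there is a second approach, through ergodic theory, in which congruence conditions play no role. If $H$ is a center-free simple Lie group of real rank at least two, then every sequence of lattices with covolume $V\to\infty$ is Benjamini--Schramm convergent, and the uniformly discrete ones satisfy the limit multiplicity formula \cite{ABB17}. A rate was recently obtained by Gekhtman, Machado, Solan and Yifrach \cite[Theorem 1.2]{GMSY26}. They show that for fixed $R$ the $R$-thin part has relative volume $O((\log^*V)^{-1/8})$, where $\log^*$ is the iterated logarithm. They also point out that, under number-theoretic assumptions, one could expect the injectivity radius to be of order $\log V$ at most points.

This leaves open how far \eqref{eq:power} extends beyond congruence lattices. The purpose of this paper is to answer that question inside a commensurability class. We show that the power saving is \emph{equivalent} to the congruence subgroup property, and that there is a wide gap between the two possible behaviors.

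We first fix the setting. Let $F$ be a number field and $G$ an absolutely almost simple, simply connected group over $F$. Let $S$ be a finite set of places which contains the archimedean ones. We assume that $G$ is isotropic at the finite places in $S$, and that
\[
 H=\prod_{v\in S}G(F_v)
\]
is not compact. Write $\A^S$ for the adeles away from $S$, and choose a compact open subgroup $K\subseteq G(\A^S)$ for which the lattice $\Gamma=G(F)\cap K$ in $H$ is torsion-free. The \emph{congruence kernel} $C$ is the kernel of the map $\widehat\Gamma\to K$ from the profinite completion, and $\Gamma$ has the \emph{congruence subgroup property} if $C$ is finite. Serre \cite{Se70} conjectured that this is the case whenever $H$ has rank at least two. See \cite{PrR10,Ra26} for the known cases.

Throughout the paper we assume the Margulis--Platonov conjecture for $G$:
\begin{itemize}
\item[(MP)] Every non-central normal subgroup of $G(F)$ is the preimage of an open normal subgroup of $\prod_vG(F_v)$, where $v$ runs over the finite places at which $G$ is anisotropic.
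\end{itemize}
This has long been known for most types, among them $B_n$, $C_n$ and the inner forms of type $A_n$; see \cite[Chapter 9]{PlR94} and \cite[\S1]{Ra26}. A proof for all $G$ is announced in the preprint \cite{Op26}.

From now on $\Delta$ denotes a subgroup of finite index in $\Gamma$, and $\nu(\Delta)=[\Gamma:\Delta]$. Implied constants may always depend on $\Gamma$. Our first result is the following.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma\backslash H$ is compact. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item\label{it:csp} The congruence kernel $C$ is finite.
\item\label{it:power} There is $\delta>0$ such that for all $h\in\HHH(H)$ and all $\Delta$
\[
 \bigl|\mu_\Delta(\widehat h)-\muPl(\widehat h)\bigr|\ll_h\nu(\Delta)^{-\delta}.
\]
\item\label{it:weak} For every $h\in\HHH(H)$ there is $\eps>0$ such that for all $\Delta$
\[
 \bigl|\mu_\Delta(\widehat h)-\muPl(\widehat h)\bigr|\ll_h\exp\bigl(-(\log\nu(\Delta))^{\eps}\bigr).
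\]
\end{enumerate}
\end{theorem}

We deduce this from a statement about the geometric side of the trace formula, for which cocompactness is not needed. Let $|\gamma|$ be the word length of $\gamma\in\Gamma$ with respect to a fixed finite generating set, and let
\[
 \varphi_\Delta(\gamma)=\frac{1}{\nu(\Delta)}\,\#\{g\in\Delta\backslash\Gamma\mid g\gamma g^{-1}\in\Delta\}
\]
be the proportion of cosets fixed by $\gamma$. By a \emph{tower} we mean a decreasing sequence of normal subgroups of finite index in $\Gamma$ with trivial intersection.

\begin{theorem}\label{thm:geom}
\begin{enumerate}[label=(\alph*)]
\item\label{it:finite} If $C$ is finite, there are $c,\delta>0$ such that
$\varphi_\Delta(\gamma)\le e^{c|\gamma|}\nu(\Delta)^{-\delta}$
for all $\Delta$ and all $\gamma\ne1$.
\item\label{it:slow} If $C$ is infinite, every semisimple $\gamma\in\Gamma\smallsetminus\{1\}$ has a power $\gamma^k\ne1$ with the following property. For every $\eps>0$ there is a decreasing sequence $(\Delta_n)$ such that $\varphi_{\Delta_n}(g)\to0$ for each $g\ne1$, but
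\[
 \varphi_{\Delta_n}(\gamma^k)\ge\exp\bigl(-(\log\nu(\Delta_n))^{\eps}\bigr)
\]
for all large $n$.
\item\label{it:tower} If $C$ is infinite, there is a tower $(N_n)$ such that $N_n$ contains a non-trivial element of length $O(\log\log\nu(N_n))$.
\end{enumerate}
\end{theorem}

When $S$ consists of the archimedean places, write $X=H/\cpt$ for the symmetric space.

\begin{cor}\label{cor:inj}
Suppose that $S$ consists of the archimedean places and that $\Gamma\backslash X$ is compact. If $C$ is finite, there are $c,\delta>0$ such that the points of $\Delta\backslash X$ with injectivity radius less than $c\log\nu(\Delta)$ have relative volume $O(\nu(\Delta)^{-\delta})$. If $C$ is infinite, there is a tower $(N_n)$ for which the injectivity radius of $N_n\backslash X$ is $O(\log\log\nu(N_n))$ at every point.
\end{cor}

Thus for the covers of a closed manifold of higher rank, the logarithmic rate mentioned in \cite{GMSY26} is equivalent to Serre's conjecture. Moreover, any lower bound for the maximal injectivity radius which grows faster than $\log\log V$ would already prove the conjecture.

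In rank one, a well-known open case of the congruence subgroup problem is that of the lattices in $\Sp(m,1)$. There the congruence kernel can be detected by non-tempered multiplicities alone. We normalize the curvature of quaternionic hyperbolic space to lie in $[-4,-1]$, so that its spectrum on functions is $[(2m+1)^2,\infty)$. Let $\mathcal N_\Delta(\lambda)$ be the number of Laplace eigenvalues $\le\lambda$ of $\Delta\backslash X$, and let $b_4(\Delta)$ be its fourth Betti number.

\begin{theorem}\label{thm:sp}
Suppose that $S$ consists of the archimedean places, that $H$ is the product of $\Sp(m,1)$, $m\ge2$, with a compact group, and that $\Gamma\backslash H$ is compact. Fix $\lambda$ with $16m-8<\lambda<(2m+1)^2$.
\begin{enumerate}[label=(\alph*)]
\item If $C$ is finite, there is $\delta>0$ such that $\mathcal N_\Delta(\lambda)\ll_\lambda\nu(\Delta)^{1-\delta}$ for all $\Delta$. If $m\ge3$, then also $b_4(\Delta)\ll\nu(\Delta)^{1-\delta}$.
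\item If $C$ is infinite, there are $A>0$ and a decreasing sequence $(\Delta_n)$ with $\nu(\Delta_n)\to\infty$ such that
\[
 \min\bigl\{\mathcal N_{\Delta_n}(\lambda),\,b_4(\Delta_n)\bigr\}\gg_\lambda\frac{\nu(\Delta_n)}{(\log\nu(\Delta_n))^{A}}.
\]
\end{enumerate}
\end{theorem}

Since (MP) is known in type $C_n$, Theorem \ref{thm:sp} is unconditional. It says that a density estimate in the style of Sarnak and Xue \cite{SX91}, with any saving in the exponent, holds for all finite covers exactly when $\Gamma$ has the congruence subgroup property.

\begin{rem}
We do not decide the congruence subgroup problem for any new group, so we obtain no new case of \eqref{eq:power}. The upper bounds for finite $C$ follow quickly from \cite{ABB17}; what is new are the converses. We also make no claim about the discrete spectrum of non-uniform lattices.
\end{rem}

\begin{rem}
The congruence subgroup property has known algebraic characterizations, in terms of index growth \cite{PlR93}, subgroup growth \cite{Lu95} and representation growth \cite{LM04}. The idea of passing to a simple quotient of an infinite congruence kernel and moving it around by the groups $G(F_v)$ comes from these papers, and Theorem \ref{thm:geom}\ref{it:tower} is close to them in spirit. Normal subgroups cannot give Theorem \ref{thm:main}, however, because along a cocompact tower the error for a fixed $h$ is eventually zero. We need subgroups of very large index which all contain one and the same element.
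\end{rem}

We finish the introduction with an outline of the construction. Take a suitable normal subgroup $\Delta_0$ of finite index in $\Gamma$, an element $\gamma\in\Delta_0$, and a finite set $B\ni1$ of elements of $G(F)$ which commute with $\gamma$. Put
\[
 \Gamma_B=\bigcap_{b\in B}b\Gamma b^{-1},\qquad\Delta_B=\bigcap_{b\in B}b\Delta_0b^{-1}.
\]
Then $\Delta_B$ is normal in $\Gamma_B$ and contains $\gamma$. The contribution of $\gamma$ to the normalized trace formula for $\Delta_B$ is therefore $\gg\nu(\Gamma_B)^{-1}$. We let $B$ correspond to a box of side $n$ in a torus through $\gamma$, spread over $d$ finite places. The congruence conditions imposed by the $n^d$ conjugates are highly redundant, and $\log\nu(\Gamma_B)\ll_dn$. If $C$ is infinite, we can choose the places so that the non-congruence conditions are independent, and then $\log\nu(\Delta_B)\gg n^d$. Since $d$ is arbitrary, this contradicts condition \ref{it:weak} of Theorem \ref{thm:main}. For Theorem \ref{thm:sp} we replace $\gamma$ by a lattice in $\Sp(m-1,1)$, and the torus by a form of $\SL(2)$ which commutes with it.

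\section{Preliminaries}

\subsection{Local groups}
Let $v$ be a finite place at which $G$ splits. We use two classical facts.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Every proper normal subgroup of $G(F_v)$ is central \cite[\S7.2]{PlR94}. In particular, $G(F_v)$ is perfect and has no proper subgroup of finite index.
\item\label{L2} Every proper open subgroup of $G(F_v)$ is bounded \cite{Pr82}.
\end{enumerate}
If $F'/F$ is a finite Galois extension, $\Spl(F')$ denotes the set of places $v\notin S$ which split completely in $F'$. If $G$ splits over $F'$, then it splits at all of these places.

\subsection{The congruence kernel}
By strong approximation, $G(F)$ is dense in $G(\A^S)$. Let $\widehat G$ be the completion of $G(F)$ for the topology in which the subgroups of finite index in $\Gamma$ form a basis of neighborhoods of $1$. There is an exact sequence of locally compact groups
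\[
 1\longrightarrow C\longrightarrow\widehat G\xrightarrow{\;\pr\;}G(\A^S)\longrightarrow1,
\]
and $\widehat\Gamma=\pr^{-1}(K)$; see \cite{PrR10}. The map $\pr$ is open, and it is closed because $C$ is compact. The closure $\widehat\Delta$ of $\Delta$ in $\widehat G$ is open and satisfies $\widehat\Delta\cap G(F)=\Delta$. By density, open subgroups $J_1\subseteq J_2$ of $\widehat G$ satisfy
\begin{equation}\label{eq:index}
 [J_2:J_1]=[J_2\cap G(F):J_1\cap G(F)].
\end{equation}

We embed $G$ into some $\GL(N)$ in such a way that $K\subseteq\prod_{v\notin S}\GL_N(\OOO_v)$. For a set of places $S'$ containing the archimedean ones, $\OOO_{S'}$ is the ring of $S'$-integers. Let $D$ be the closure of the commutator subgroup $[C,\widehat G]$. We need two known results.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The group $C/D$ is finite. This is a consequence of the finiteness of the metaplectic kernel; see \cite{PrR10}.
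\item\label{C2} Let $F'/F$ be a finite Galois extension which splits $G$, let $\Sigma$ be a cofinite subset of $\Spl(F')$, and put $S'=S\cup\Sigma$. Then the profinite completion of $G(\OOO_{S'})$ maps injectively to $G(\A^{S'})$. This is due to Prasad and Rapinchuk \cite{PrR16}, and it is a special case of \cite[Theorem 1.1]{Ra26}.
\end{enumerate}
The hypothesis (MP) enters our argument through \ref{C2}.

\subsection{Congruence subgroups}
For a non-zero ideal $\aaa\subseteq\OOO_S$ let $K(\aaa)\subseteq\prod_{v\notin S}G(\OOO_v)$ be the principal congruence subgroup of level $\aaa$. The following bound holds whether or not $C$ is finite.

\begin{lemma}\label{lem:congruence}
There are $c,\delta>0$ such that $\varphi_\Delta(\gamma)\le e^{c|\gamma|}\nu(\Delta)^{-\delta}$ for every congruence subgroup $\Delta\subseteq\Gamma$ and every $\gamma\ne1$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.11 and \S5]{ABB17} there are a subgroup $\Gamma'$ of finite index in $G(\OOO_S)$ and constants $c_1,\delta>0$ with the following property. If $\Delta'$ is a congruence subgroup of $\Gamma'$, then an element $g\ne1$ of word length $l$ in $\Gamma'$ fixes at most $e^{c_1l}[\Gamma':\Delta']^{1-\delta}$ cosets of $\Delta'$. We may assume $\delta<1$.

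Choose a normal subgroup $\Gamma''$ of $\Gamma$ of finite index $k$ with $\Gamma''\subseteq\Gamma'$. Then $g=\gamma^k$ is a non-trivial element of $\Gamma''$ whose length in $\Gamma'$ is $O(|\gamma|)$, and it fixes every coset fixed by $\gamma$. The set $\Delta\backslash\Gamma$ consists of at most $k$ orbits under $\Gamma''$. Each of them embeds $\Gamma''$-equivariantly into $(\Gamma'\cap\Delta_1)\backslash\Gamma'$ for some $\Gamma$-conjugate $\Delta_1$ of $\Delta$, and $[\Gamma':\Gamma'\cap\Delta_1]\le[\Gamma':\Gamma'']\nu(\Delta)$. Hence $\gamma$ fixes $\ll e^{c_2|\gamma|}\nu(\Delta)^{1-\delta}$ cosets. As $|\gamma|\ge1$, the implied constant can be absorbed into the exponential.
\end{proof}

\section{Geometric limit multiplicity property}

The main step in the proof of Theorem \ref{thm:geom} is the following construction.

\begin{proposition}\label{prop:conjugates}
Suppose that $C$ is infinite. Let $G_1\ne1$ be a connected $F$-subgroup of $G$ which is a torus or is semisimple. There is a subgroup $\Gamma^*$ of finite index in $\Gamma$ with the following property. Let $\Delta_0\subseteq\Gamma^*$ be normal of finite index in $\Gamma$, and let $d\ge1$. Then there are $c>0$ and finite sets $1\in B_1\subseteq B_2\subseteq\dots\subseteq G_1(F)$ such that the groups
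\[
 \Gamma_n=\bigcap_{b\in B_n}b\Gamma b^{-1},\qquad\Delta_n=\bigcap_{b\in B_n}b\Delta_0b^{-1}
\]
satisfy the following.
\begin{enumerate}[label=(\roman*)]
\item\label{it:level} There is a tower $(\Gamma_n')$ with $\Gamma_n'\subseteq\Gamma_n$ and $\nu(\Gamma_n')\le e^{cn}$.
\item\label{it:growth} We have $\log[\Gamma_n:\Delta_n]\gg n^d$ as $n\to\infty$. If $G_1$ is semisimple, then even $\log[\Gamma_n:\Delta_n]\gg2^n$.
\end{enumerate}
\end{proposition}

We prove the proposition in Section \ref{sec:proof}, after the preparations of Sections \ref{sec:kernel} and \ref{sec:translates}. Note that $\Gamma_n$ is a congruence subgroup, that $\Delta_n$ is normal in $\Gamma_n$, and that $g\mapsto(b^{-1}gb)_b$ induces an embedding
\begin{equation}\label{eq:embedding}
 \Gamma_n/\Delta_n\hookrightarrow(\Gamma/\Delta_0)^{B_n}.
\end{equation}
Moreover, an element of $\Delta_0$ which commutes with $G_1(F)$ lies in every $\Delta_n$.

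\begin{proof}[Proof of Theorem \ref{thm:geom}]
\ref{it:finite} The group $\Delta^c=G(F)\cap\widehat\Delta C$ is a congruence subgroup of $\Gamma$ which contains $\Delta$, and $[\Delta^c:\Delta]\le|C|$ by \eqref{eq:index}. Since $\varphi_\Delta\le\varphi_{\Delta^c}$, the claim follows from Lemma \ref{lem:congruence} after enlarging $c$.

\ref{it:slow} Let $G_1$ be a maximal $F$-torus containing $\gamma$. Fix $\Delta_0$ as in Proposition \ref{prop:conjugates}, and fix $k\ge1$ with $\gamma^k\in\Delta_0$. Neither choice depends on $d$. Given $\eps$, apply the proposition with some $d>1/\eps$. The element $\gamma^k$ lies in $\Delta_n$, so it fixes every coset in $\Delta_n\backslash\Gamma_n$. Hence
\[
 \varphi_{\Delta_n}(\gamma^k)\ge\nu(\Gamma_n)^{-1}\ge e^{-cn}.
\]
As $n\ll(\log\nu(\Delta_n))^{1/d}$, this is the required lower bound.

The decreasing sequence $(\Gamma_n)$ does not become stationary. Indeed, a finitely generated group has only finitely many homomorphisms to $\Gamma/\Delta_0$, so by \eqref{eq:embedding} the index $[\Gamma_n:\Delta_n]$ would otherwise be bounded. Lemma \ref{lem:congruence} now gives $\varphi_{\Delta_n}(g)\le\varphi_{\Gamma_n}(g)\to0$ for $g\ne1$.

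\ref{it:tower} Apply the proposition with $G_1=G$, and put
\[
 N_n=\Gamma_n'\cap\bigcap_{g\in\Gamma}g\Delta_ng^{-1}.
\]
This is a tower with $\log\log\nu(N_n)\gg n$ for large $n$. The group $\Gamma$ contains a non-abelian free group and hence has exponential growth. By the pigeonhole principle, $\Gamma_n'$ contains an element $g_n\ne1$ with $|g_n|\ll n$. Let $k=\nu(\Delta_0)$. Every $\Gamma$-conjugate of $g_n$ lies in $\Gamma_n$, so its $k$-th power lies in $\Delta_n$ by \eqref{eq:embedding}. Thus $g_n^k\in N_n$, and $g_n^k\ne1$ because $\Gamma$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inj}]
Let $\FFF_X\subseteq X$ be a bounded fundamental domain for $\Gamma$. The point $\Delta gx$, with $g\in\Gamma$ and $x\in\FFF_X$, has injectivity radius less than $R$ precisely when some $\gamma\ne1$ satisfies $g\gamma g^{-1}\in\Delta$ and $\dist(x,\gamma x)<2R$. Such a $\gamma$ has $|\gamma|\le c_1(R+1)$. If $C$ is finite, the relative volume of these points is therefore at most
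\[
 \sum_{0<|\gamma|\le c_1(R+1)}\varphi_\Delta(\gamma)\le e^{c_2(R+1)}\nu(\Delta)^{-\delta},
\]
and we take for $R$ a small multiple of $\log\nu(\Delta)$. If $C$ is infinite, we use the tower of Theorem \ref{thm:geom}\ref{it:tower}, the normality of $N_n$, and the bound $\dist(x,\gamma x)\ll|\gamma|$ on $\FFF_X$.
\end{proof}

\section{Auxiliary results on the congruence kernel}\label{sec:kernel}

In Sections \ref{sec:kernel}--\ref{sec:proof} we assume that $C$ is infinite, and $F'\ne F$ denotes a finite Galois extension of $F$ which splits $G$.

\subsection{Local covering groups}
By \ref{C1}, the group $\widehat G/D$ is a central extension of $G(\A^S)$ by the finite group $C/D$. For $v\in\Spl(F')$ let $P_v\subseteq\widehat G/D$ be the preimage of $G(F_v)$, and put $\widetilde G_v=[P_v,P_v]$. This is a perfect normal subgroup of $\widehat G/D$ which maps onto $G(F_v)$. Since $C/D$ is central,
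\begin{equation}\label{eq:onto}
 \text{a subgroup of $P_v$ which maps onto $G(F_v)$ contains $\widetilde G_v$.}
\end{equation}
Together with \ref{L1} this shows that $\widetilde G_v$ has no proper subgroup of finite index. For $v\ne w$ the groups $P_v$ and $P_w$ commute, because the commutator defines a bimultiplicative map $G(F_v)\times G(F_w)\to C/D$ and $G(F_v)$ is perfect.

\subsection{A smooth representation}
The profinite group $D$ is infinite. Hence it has an open normal subgroup $U$ for which $\Phi=D/U$ is a finite simple group. We define a prime $p$, an $\F_p$-vector space $\Pi$ and a non-zero vector $f\in\Pi$ as follows.
\begin{itemize}
\item If $\Phi$ is abelian, then $p=|\Phi|$, $\Pi$ is the space of continuous homomorphisms $D\to\F_p$, and $f$ is a homomorphism with kernel $U$.
\item If $\Phi$ is not abelian, then $p=2$, $\Pi$ has as a basis the open normal subgroups of $D$ with quotient isomorphic to $\Phi$, and $f$ is the basis vector $U$.
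\end{itemize}
In both cases $\widehat G$ acts on $\Pi$ by conjugation, and $D$ acts trivially. The action is smooth, that is, all stabilizers are open. Indeed, an open subgroup of $D$ contains $J\cap D$ for some open normal subgroup $J$ of $\widehat\Gamma$, and $J$ centralizes $D/(J\cap D)$.

If $x_1,\dots,x_s\in\widehat G$ and the vectors $x_1f,\dots,x_sf$ are linearly independent, then
\begin{equation}\label{eq:independent}
 \Bigl[D:\bigcap_{i=1}^sx_iUx_i^{-1}\Bigr]=|\Phi|^s\ge2^s.
\end{equation}
In the abelian case this is linear algebra. In the other case it holds because a group maps onto the product of any finite number of its non-abelian simple quotients with distinct kernels.

\begin{proposition}\label{prop:moved}
For every non-zero $f'\in\Pi$ there are infinitely many $v\in\Spl(F')$ such that $\widetilde G_v$ does not fix $f'$.
\end{proposition}

For the proof we need the following lemma, which is a variant of the centrality criteria in \cite[\S2]{PrR16}.

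\begin{lemma}\label{lem:central}
Let $D_1\subseteq C$ be a closed normal subgroup of $\widehat G$, and put $E=\widehat G/D_1$ and $\bar C=C/D_1$. Let $\Sigma$ be a cofinite subset of $\Spl(F')$. If the image in $G(\A^S)$ of the centralizer of $\bar C$ in $E$ contains $G(F_v)$ for all $v\in\Sigma$, then $\bar C$ is central in $E$.
\end{lemma}

\begin{proof}
We write $\pr$ also for the map $E\to G(\A^S)$, and we put $S'=S\cup\Sigma$. Then $G(\A^S)=G(\A_\Sigma)\times G(\A^{S'})$, where the first factor is the restricted product over $\Sigma$.

For $v\in\Sigma$, the centralizer of $\bar C$ in $\pr^{-1}(G(F_v))$ is a central extension of $G(F_v)$. Its commutator subgroup $M_v$ is perfect and normal in $E$, and it maps onto $G(F_v)$. Let $E'=\pr^{-1}(G(\A^{S'}))$. For $x\in E'$, the map $y\mapsto[x,y]$ sends $M_v$ to its central subgroup $M_v\cap\bar C$. It is therefore a homomorphism, and it is trivial because $M_v$ is perfect.

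Let $M$ be the closed normal subgroup of $E$ generated by the groups $M_v$, $v\in\Sigma$. We have just shown that $M$ commutes with $E'$. Since $\pr$ is closed, $\pr(M)=G(\A_\Sigma)$, and so $E=ME'$. The group $M\cap\bar C$ lies in both $M$ and $E'$, hence it is central in $E$.

It remains to show that $\bar C\subseteq M$. The quotient $E/M$ is an extension of $G(\A^{S'})$ by the profinite group $\bar C/(M\cap\bar C)$, and $G(F)$ is dense in it. Let $J\subseteq E/M$ be the preimage of $\prod_{v\notin S'}G(\OOO_v)$. This is an open profinite subgroup, in which $G(\OOO_{S'})$ is dense. The profinite completion of $G(\OOO_{S'})$ therefore maps onto $J$. By \ref{C2} the composition of this map with $J\to G(\A^{S'})$ is injective. Hence the kernel $\bar C/(M\cap\bar C)$ of $J\to G(\A^{S'})$ is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moved}]
Suppose that $\widetilde G_v$ fixes $f'$ for all $v$ in a cofinite subset $\Sigma$ of $\Spl(F')$. Let $U'$ be the kernel of $f'$ in the abelian case, and a member of the finite support of $f'$ in the other case. Let $v\in\Sigma$. As $\widetilde G_v$ has no proper subgroup of finite index, it fixes $U'$ and maps trivially to $\Out(D/U')$. As it is normal in $\widehat G/D$, the same is true for every $\widehat G$-conjugate of $U'$.

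Let $D_1$ be the intersection of these conjugates, and define $E$ and $\bar C$ as in Lemma \ref{lem:central}. The group $D/D_1$ embeds into the product of the quotients of $D$ by the distinct conjugates of $U'$, and in the non-abelian case it is the full product. In both cases it follows that the preimage of $\widetilde G_v$ in $E$ acts on $D/D_1$ by inner automorphisms. Hence the centralizer $Y_v$ of $D/D_1$ in $\pr^{-1}(G(F_v))\subseteq E$ maps onto $G(F_v)$.

The group $Y_v$ acts trivially on $D/D_1$ and on $C/D$. The automorphisms of $\bar C$ with these two properties form an abelian group. So $[Y_v,Y_v]$ centralizes $\bar C$, and it still maps onto $G(F_v)$. By Lemma \ref{lem:central}, $\bar C$ is central in $E$. This means that $D\subseteq D_1$, which is impossible since $D_1\subseteq U'\ne D$.
\end{proof}

\section{Independence of translates}\label{sec:translates}

In this section we produce many linearly independent translates of $f$ by elements of small height.

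\subsection{Translates under tori}
We call $a\in P_v$ \emph{unbounded} if its image generates an unbounded subgroup of $G(F_v)$.

\begin{proposition}\label{prop:tori}
For every $d\ge1$ there are distinct places $v_1,\dots,v_d\in\Spl(F')$ such that for all unbounded elements $a_i\in P_{v_i}$ the vectors
\[
 a_1^{n_1}\cdots a_d^{n_d}f,\qquad(n_1,\dots,n_d)\in\Z^d,
\]
are linearly independent over $\F_p$.
\end{proposition}

The proof uses the following form of Mautner's lemma.

\begin{lemma}\label{lem:mautner}
Let $v\in\Spl(F')$ and let $a\in P_v$ be unbounded. Let $W$ be a finite-dimensional subspace of a smooth representation of $P_v$ over an arbitrary field. If $aW=W$, then $\widetilde G_v$ fixes $W$ pointwise.
\end{lemma}

\begin{proof}
The pointwise stabilizer $J\subseteq P_v$ of $W$ is open and is normalized by $a$. Its image in $G(F_v)$ is thus an open subgroup with unbounded normalizer. By \ref{L2} this image is normal, and by \ref{L1} it is all of $G(F_v)$. Now apply \eqref{eq:onto}.
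\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tori}]
Applying Proposition \ref{prop:moved} $d$ times, we find distinct places $v_i\in\Spl(F')$ and elements $g_i\in\widetilde G_{v_i}$ with
\[
 (g_1-1)\cdots(g_d-1)f\ne0.
\]
The factors commute with each other. For $0\le j\le d$ let $R_j=\F_p[T_1^{\pm1},\dots,T_j^{\pm1}]$ act on $\Pi$ by $T_i\mapsto a_i$. We prove the following claim by induction on $j$: if $w\in\Pi$ satisfies $(g_1-1)\cdots(g_j-1)w\ne0$, then no non-zero element of $R_j$ annihilates $w$. The case $j=d$, $w=f$ is the proposition, and the case $j=0$ is trivial.

Let $j\ge1$, and suppose that a non-zero element of $R_j$ annihilates $w$. Let $\mathbb K$ be the fraction field of $R_{j-1}$. Since $P_{v_j}$ commutes with $a_1,\dots,a_{j-1}$, the space $\mathbb K\otimes_{R_{j-1}}\Pi$ is a smooth representation of $P_{v_j}$ over $\mathbb K$. By our assumption the vectors $a_j^n(1\otimes w)$, $n\in\Z$, span a finite-dimensional subspace. Lemma \ref{lem:mautner} gives $1\otimes(g_j-1)w=0$. In other words, $(g_j-1)w$ is annihilated by a non-zero element of $R_{j-1}$. This contradicts the induction hypothesis for the vector $(g_j-1)w$.
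\end{proof}

\subsection{Translates under $\SL(2)$}
Let $v\in\Spl(F')$ be a place not dividing $2p\,|C/D|$ such that $\widetilde G_v$ does not fix $f$. Such places exist by Proposition \ref{prop:moved}. Let $\varpi$ be a uniformizer at $v$. Given a non-trivial homomorphism $\iota:\SL(2)\to G$ over $F_v$, put
\[
 u(x)=\iota\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right),\qquad
 t(y)=\iota\left(\begin{smallmatrix}y&0\\0&y^{-1}\end{smallmatrix}\right).
\]

\begin{lemma}\label{lem:unipotent}
Let $W_n\subseteq\Pi$ be the span of the translates of $f$ by all elements of $P_v$ which lie over some $u(x)t(y)$ with $x\in\varpi^{-n}\OOO_v$ and $y\in\OOO_v^\times$. There is $j\ge0$ such that $\dim W_n\ge3^{n-j}$ for all $n\ge j$.
\end{lemma}

\begin{proof}
Let $\ell$ be the residue characteristic of $v$. The group $u(F_v)$ is an increasing union of pro-$\ell$ groups, and $\ell\nmid|C/D|$. Hence $u$ has a unique lift to a continuous homomorphism $\tilde u:F_v\to P_v$. By uniqueness, every lift $\tilde t(y)$ of $t(y)$ satisfies
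\[
 \tilde t(y)\tilde u(x)\tilde t(y)^{-1}=\tilde u(y^2x).
\]
If $\tilde u(F_v)$ fixed $f$, the stabilizer of $f$ in $P_v$ would have open and unbounded image in $G(F_v)$. It would then contain $\widetilde G_v$, by \ref{L2} and \eqref{eq:onto}. So there is $j\ge0$ such that $\tilde u(\varpi^{-j}\OOO_v)$ does not fix $f$.

Let $n\ge j$, and extend scalars to $\overline{\F}_p$, which does not change dimensions. Since $\ell\ne p$, the space $W_n$ is a direct sum of eigenspaces for $\tilde u(\varpi^{-n}\OOO_v)$. The vector $f$ has a non-zero component for some character $\psi$ of $\varpi^{-n}\OOO_v$ which is non-trivial on $\varpi^{-j}\OOO_v$. Then $\tilde t(y)^{-1}f$ has a non-zero component for the character $\psi_y(x)=\psi(y^2x)$, so all $\psi_y$ with $y\in\OOO_v^\times$ occur in $W_n$.

If $\psi_y=\psi_z$, then $\psi$ is trivial on $(y^2-z^2)\varpi^{-n}\OOO_v$, which forces $y^2\equiv z^2$ modulo $\varpi^{n-j+1}$. If $q\ge3$ is the size of the residue field, the number of distinct $\psi_y$ is therefore at least $\frac12(q-1)q^{n-j}\ge3^{n-j}$.
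\end{proof}

\section{Proof of Proposition \ref{prop:conjugates}}\label{sec:proof}

Choose $F'$ so that it splits both $G$ and $G_1$. We have to replace the local elements of the previous section by rational ones. By the finiteness of the class number \cite[Theorem 5.1]{PlR94}, there is a compact set $\Omega\subseteq G_1(\A^S)$ containing $1$ with
\[
 G_1(\A^S)=G_1(F)\,\Omega.
\]
Its preimage $\widehat\Omega\subseteq\widehat G$ is compact as well. Since $U$ and $K$ have open normalizers, each of the intersections
\[
 U^*=\bigcap_{y\in\widehat\Omega}yUy^{-1},\qquad K^*=\bigcap_{y\in\Omega}y^{-1}Ky
\]
has only finitely many distinct terms. Hence $U^*$ is open in $C$, and $K^*$ contains $K(\aaa)$ for some ideal $\aaa$. Choose an open subgroup $J^*\subseteq\widehat\Gamma$ with $J^*\cap C\subseteq U^*$, and put $\Gamma^*=\Gamma\cap J^*$. This group does not depend on $d$.

Now let $\Delta_0$ and $d$ be given. We define a finite set $V$ of places and finite sets $X_n\subseteq\pr^{-1}(G_1(\A^S))$ such that the vectors $xf$, $x\in X_n$, are linearly independent.
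\begin{itemize}
\item If $G_1$ is a torus, take $V=\{v_1,\dots,v_d\}$ from Proposition \ref{prop:tori}. Since $G_1$ splits at $v_i$, there is an unbounded $a_i\in P_{v_i}$ lying over $G_1(F_{v_i})$. Let $X_n$ consist of one lift to $\widehat G$ of each $a_1^{n_1}\cdots a_d^{n_d}$ with $0\le n_i<n$. Then $|X_n|=n^d$.
\item If $G_1$ is semisimple, take $V=\{v\}$ as in Lemma \ref{lem:unipotent}. Since $G_1$ splits at $v$, we can choose $\iota$ with values in $G_1$. Let $X_n$ consist of lifts of elements $u(x)t(y)$ as in that lemma, chosen so that the corresponding translates of $f$ form a basis of $W_n$. Then $|X_n|\gg3^n$.
\end{itemize}
In both cases there is an integer $c_1\ge1$ with the following property. For $x\in X_n$, the adele $\pr(x)$ is trivial outside $V$, and at the places in $V$ the matrix entries of $\pr(x)^{\pm1}$ have valuation at least $-c_1n$.

Write each $x\in X_n$ as $x=b_xy_x$ with $b_x\in G_1(F)$ and $y_x\in\widehat\Omega$, and put
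\[
 B_n=\{1\}\cup\{b_x\mid x\in X_1\cup\dots\cup X_n\}.
\]

We first prove \ref{it:level}. Let $\qqq$ be the product of the prime ideals in $V$, and let $K_n=K(\aaa\qqq^{2c_1n})\subseteq K$. For $x\in X_1\cup\dots\cup X_n$ we have $\pr(x)^{-1}K_n\pr(x)\subseteq K(\aaa)\subseteq K^*$, and therefore
\[
 b_x^{-1}K_nb_x\subseteq\pr(y_x)K^*\pr(y_x)^{-1}\subseteq K.
\]
So $\Gamma_n'=G(F)\cap K_n$ is contained in $\Gamma_n$. These groups form a tower, and
\[
 \nu(\Gamma_n')\le\bigl|\GL_N(\OOO_S/\aaa\qqq^{2c_1n})\bigr|\le e^{cn}
\]
for a suitable $c$.

For \ref{it:growth} consider the open subgroups
\[
 J_1=\bigcap_{b\in B_n}b\widehat\Delta_0b^{-1}\subseteq J_2=\bigcap_{b\in B_n}b\widehat\Gamma b^{-1}
\]
of $\widehat G$. They meet $G(F)$ in $\Delta_n$ and $\Gamma_n$, respectively, and $J_2$ contains $C$. We have $\widehat\Delta_0\cap C\subseteq U^*$, so that for $x\in X_n$
\[
 J_1\cap C\subseteq b_xU^*b_x^{-1}\subseteq b_xy_xUy_x^{-1}b_x^{-1}=xUx^{-1}.
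\]
By \eqref{eq:index} and \eqref{eq:independent} we get
\[
 [\Gamma_n:\Delta_n]=[J_2:J_1]\ge[C:J_1\cap C]\ge\Bigl[D:\bigcap_{x\in X_n}xUx^{-1}\Bigr]\ge2^{|X_n|}.
\]
This finishes the proof of Proposition \ref{prop:conjugates}.\qed

\section{Spectral limit multiplicity property}

In this section $\Gamma\backslash H$ is compact. Equivalently, $G$ is anisotropic over $F$, and so all elements of $\Gamma$ are semisimple.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\FFF\subseteq H$ be a relatively compact fundamental domain for $\Gamma$ which contains a neighborhood of $1$. The trace of $h$ on $L^2(\Delta\backslash H)$ is the integral of $\sum_{\gamma\in\Delta}h(x^{-1}\gamma x)$ over $\Delta\backslash H$. Splitting $\Delta\backslash H$ into translates of $\FFF$ gives
\begin{equation}\label{eq:trace}
 \mu_\Delta(\widehat h)-\muPl(\widehat h)
 =\frac1{\vol(\FFF)}\sum_{\gamma\in\Gamma\smallsetminus\{1\}}\varphi_\Delta(\gamma)\int_\FFF h(x^{-1}\gamma x)\,dx.
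\end{equation}
The integral vanishes for all $\gamma$ outside a finite set which is independent of $\Delta$. Hence \ref{it:csp} implies \ref{it:power} by Theorem \ref{thm:geom}\ref{it:finite}. Clearly \ref{it:power} implies \ref{it:weak}.

Suppose that $C$ is infinite, and let $\gamma^k$ be as in Theorem \ref{thm:geom}\ref{it:slow}. Choose a non-negative bi-$\cpt$-invariant $h\in\HHH(H)$ with $h(\gamma^k)>0$. All terms of \eqref{eq:trace} are then non-negative, and the integral belonging to $\gamma^k$ is positive. So for this one function $h$ and every $\eps>0$ there is a sequence $(\Delta_n)$ with $\nu(\Delta_n)\to\infty$ and
\[
 \mu_{\Delta_n}(\widehat h)-\muPl(\widehat h)\gg_h\exp\bigl(-(\log\nu(\Delta_n))^{\eps/2}\bigr).
\]
Thus \ref{it:weak} fails.
\end{proof}

From now on $S$ consists of the archimedean places. Let $\lambda_j(X)$ be the bottom of the spectrum of the Hodge Laplacian on square-integrable $j$-forms on $X$. The upper bounds in Theorem \ref{thm:sp} come from the following standard argument; compare \cite{SX91,ABB17}.

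\begin{lemma}\label{lem:upper}
Suppose that $C$ is finite and that $0\le\lambda<\lambda_j(X)$. There is $\delta'>0$ such that the Hodge Laplacian on the $j$-forms of $\Delta\backslash X$ has $\ll_\lambda\nu(\Delta)^{1-\delta'}$ eigenvalues in $[0,\lambda]$.
\end{lemma}

\begin{proof}
Let $p_t(x,y)$ be the heat kernel on the $j$-forms of $X$. For $t\ge1$ we have
\[
 \tr p_t(x,x)\ll e^{-\lambda_j(X)t},\qquad\|p_t(x,y)\|\ll e^{c_1t-\dist(x,y)^2/4t}.
\]
The first bound follows from the spectral theorem. The second holds because the curvature term in the Weitzenb\"ock formula is bounded, and because the scalar heat kernel of $X$ is dominated by the Euclidean one.

As in \eqref{eq:trace}, the heat trace of $\Delta\backslash X$ is
\[
 \ll\nu(\Delta)\Bigl(e^{-\lambda_j(X)t}+\sup_{x\in\FFF_X}\sum_{\gamma\ne1}\varphi_\Delta(\gamma)\|p_t(x,\gamma x)\|\Bigr).
\]
For $x\in\FFF_X$ we have $|\gamma|\ll1+\dist(x,\gamma x)$, and the number of $\gamma$ with $\dist(x,\gamma x)\le r$ grows at most exponentially in $r$. By Theorem \ref{thm:geom}\ref{it:finite} the sum is therefore $\ll\nu(\Delta)^{-\delta}e^{c_2t}$. Each eigenvalue in $[0,\lambda]$ contributes at least $e^{-\lambda t}$ to the heat trace, so their number is
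\[
 \ll\nu(\Delta)\bigl(e^{-(\lambda_j(X)-\lambda)t}+\nu(\Delta)^{-\delta}e^{(c_2+\lambda)t}\bigr).
\]
Now take $t=1+\eta\log\nu(\Delta)$ with $\eta>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sp}]
The space $X$ has dimension $4m$, and $\lambda_0(X)=(2m+1)^2$. Since $\Sp(m,1)$ has a compact Cartan subgroup, $\lambda_j(X)>0$ for all $j\ne2m$ \cite[\S1]{Ol02}. Part (a) thus follows from Lemma \ref{lem:upper}, applied with $j=0$, and with $j=4$ and $\lambda=0$.

Suppose now that $C$ is infinite. The group $G$ is of type $C_{m+1}$, so it is the unitary group of a hermitian space over a quaternion algebra. Choose an $F$-rational line in this space which is positive at the place where $G$ has signature $(m,1)$. Let $G_1$ and $L$ be the unitary groups of this line and of its orthogonal complement. They commute, and $G_1$ is a form of $\SL(2)$. Let $\sigma=-1\in G_1(F)$. The fixed point set $Y\subseteq X$ of $\sigma$ is the symmetric space of $L$, a quaternionic hyperbolic space of dimension $4m-4$.

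Apply Proposition \ref{prop:conjugates} to $G_1$, with $\Delta_0\subseteq\Gamma^*\cap\sigma\Gamma\sigma$. As $2^n\ll\log\nu(\Delta_n)$, there is $A>0$ with
\begin{equation}\label{eq:deck}
 [\Gamma_n:\Delta_n]\ge e^{-cn}\nu(\Delta_n)\gg\frac{\nu(\Delta_n)}{(\log\nu(\Delta_n))^A}.
\end{equation}
The group $\Lambda=\Delta_0\cap L(F)$ lies in every $\Delta_n$. It acts cocompactly on $Y$, because $L$ is anisotropic.

The finite group $\Gamma_n/\Delta_n$ acts by isometries on $\Delta_n\backslash X$. Let $Q\subseteq X$ be compact, with image $Q_n$ in $\Delta_n\backslash X$. The number of $g\in\Gamma_n/\Delta_n$ for which $gQ_n$ meets $Q_n$ is at most $\#\{g\in\Gamma\mid gQ\cap Q\ne\emptyset\}$, which does not depend on $n$. A greedy choice shows that
\begin{equation}\label{eq:disjoint}
 Q_n\text{ has }\gg_Q[\Gamma_n:\Delta_n]\text{ pairwise disjoint translates.}
\end{equation}

\emph{Eigenvalues.} We use the eigenfunction attached to $Y$, in the spirit of \cite{BLS92}. Let $r$ be the distance from $Y$. In normal coordinates around $Y$, the radial density of the volume is proportional to $(\cosh r)^{4m-1}(\sinh r)^3$. The positive Laplacian therefore sends a function $u(r)$ to
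\[
 -u''-\bigl((4m-1)\tanh r+3\coth r\bigr)u'.
\]
For $u=(\cosh r)^{-s}$ this equals $\bigl(4s-s(s+2-4m)\tanh^2r\bigr)u$. With $s=4m-2$ we obtain an eigenfunction with eigenvalue $16m-8$. Since $2s>4m+2$, this function and its gradient are square-integrable on $\Lambda\backslash X$. Truncating it, we get a compactly supported smooth function $\phi$ on $\Lambda\backslash X$ with $\|\nabla\phi\|_2^2<\lambda\|\phi\|_2^2$.

Define a Lipschitz function on $\Delta_n\backslash X$ by
\[
 \phi_n(x)=\Bigl(\sum_{g\in\Lambda\backslash\Delta_n}\phi(gx)^2\Bigr)^{1/2}.
\]
Then $\|\phi_n\|_2=\|\phi\|_2$, and $\|\nabla\phi_n\|_2\le\|\nabla\phi\|_2$ by the Cauchy--Schwarz inequality. The support of $\phi_n$ lies in $Q_n$ for a compact set $Q$ independent of $n$. By \eqref{eq:disjoint} and the min-max principle, $\mathcal N_{\Delta_n}(\lambda)\gg_\lambda[\Gamma_n:\Delta_n]$.

\emph{Betti numbers.} Let $Z$ be the image of $Y$ in $\Delta_n\backslash X$. We check as in \cite{Mi76} that it is embedded. Suppose that $g\in\Delta_n$ sends a point $y\in Y$ into $Y$. Then $g^{-1}\sigma g\sigma$ lies in $\Gamma$ and fixes $y$, so it is trivial. Hence $g$ commutes with $\sigma$ and preserves $Y$. It follows that $Z$ is a closed submanifold of codimension $4$. It is oriented, because the stabilizer $\Sp(m-1,1)\times\Sp(1)$ of $Y$ in $\Sp(m,1)$ is connected.

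Let $\omega$ be the invariant quaternionic $4$-form on $X$. Its restriction spans the invariant $4$-forms on $Y$, and $\omega^{m-1}$ restricts to a volume form on $Y$. The Euler form of the normal bundle of $Y$ is invariant, so it equals $\kappa\,\omega|_Y$ for a constant $\kappa$. Up to sign, it agrees at the base point with the Euler form for the compact duals $\mathbb{HP}^{m-1}\subseteq\mathbb{HP}^m$. The latter represents a generator of $H^4(\mathbb{HP}^{m-1},\Z)$. Hence $\kappa\ne0$.

Since $\Lambda\backslash Y$ is compact, $Z=Q_n$ for a compact set $Q$ independent of $n$. By \eqref{eq:disjoint} there are pairwise disjoint translates $Z_1,\dots,Z_l$ of $Z$ with $l\gg[\Gamma_n:\Delta_n]$. Their Poincar\'e duals $\eta_i\in H^4(\Delta_n\backslash X,\mathbb R)$ satisfy
\[
 \int_{Z_j}\eta_i\wedge\omega^{m-2}=
 \begin{cases}
 \kappa\int_Z\omega^{m-1}\ne0&\text{if }i=j,\\
 0&\text{if }i\ne j.
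 \end{cases}
\]
They are therefore linearly independent, and $b_4(\Delta_n)\gg[\Gamma_n:\Delta_n]$. Together with \eqref{eq:deck} this proves part (b).
\end{proof}

\end{document}
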